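\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\abar}{\overline{\alpha}}
\newcommand{\calU}{\mathcal U}
\newcommand{\calC}{\mathcal C}
\newcommand{\calN}{\mathcal N}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prob}{Problem}

\begin{document}

\title[Uniqueness of optimal habitats and membranes]
{Uniqueness of optimal habitats and of high-contrast composite membranes
in convex plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Among the subsets $D$ of area $A$ of a domain $\Omega$, we look for those
which minimize the first Dirichlet eigenvalue of $-\Delta+\alpha\chi_D$.
Chanillo, Grieser, Imai, Kurata and Ohnishi conjectured that the minimizer is
unique if $\Omega$ is convex. We prove this for every bounded convex plane
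domain and every $A$, for all $\alpha$ above a number $\alpha_0$ which lies
strictly below their threshold $\abar_\Omega(A)$. This range contains the whole
of the optimal habitat problem of Cantrell and Cosner with Dirichlet
conditions, as well as composite membranes of high contrast. No smoothness or
symmetry of $\Omega$ is assumed.

We also prove a Brunn--Minkowski inequality for the area of the optimal
habitat, and we solve the associated Minkowski problem.
\end{abstract}

\maketitle

\section{Problem and Main Results}\label{secintro}

This paper is about uniqueness in two design problems.
\begin{quote}{\bf Problem (P) }
Arrange given amounts of a light and a heavy material in a membrane of given
shape, clamped at its edge, so as to make the fundamental tone lowest.
\end{quote}
\begin{quote}{\bf Problem (H) }
Arrange given amounts of unfavorable and favorable ground in a habitat with
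lethal boundary, so as to let a population survive for the widest range of
diffusion rates.
\end{quote}
In both cases one is given a bounded domain $\Omega\subset\R^2$, a number
$A\in(0,|\Omega|)$, and constants $\rho_-<\rho_+$ with $\rho_+>0$. One minimizes
the positive principal Dirichlet eigenvalue $\Theta$ of
$$-\Delta u=\Theta\,(\rho_-\chi_D+\rho_+\chi_{\Omega\setminus D})\,u$$
over all $D\subset\Omega$ with $|D|=A$. Problem (P) is the case $\rho_-\ge0$ and
goes back to Krein [Kr]. Problem (H) is the case $\rho_-<0$ and is due to
Cantrell and Cosner [CCo].

Chanillo, Grieser, Imai, Kurata and Ohnishi [CGIKO] introduced a formulation
which contains both. Let $\lambda_\Omega(\alpha,D)$ be the first Dirichlet
eigenvalue of $-\Delta+\alpha\chi_D$, where $\alpha>0$, and put
$$\Lambda_\Omega(\alpha,A)=\inf_{D\subset\Omega,\ |D|=A}\lambda_\Omega(\alpha,D).$$
A minimizer $D$ is an \emph{optimal configuration}. Together with its positive
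eigenfunction $u$ it forms an \emph{optimal pair}. Sets are identified modulo
null sets. We shall use the following facts
[CGIKO, Theorem 1 and Proposition 10]. Optimal pairs exist, and
$D=\{u\le t\}$ for some $t>0$. The function $\Lambda_\Omega$ is continuous and
is strictly increasing in $A$. The difference $\Lambda_\Omega(\alpha,A)-\alpha$
is strictly decreasing in $\alpha$, and it vanishes at a number
$\abar_\Omega(A)$.

If $\Theta$ is the minimal eigenvalue in (P) or (H) and
$\alpha=\Theta(\rho_+-\rho_-)$, then the Rayleigh principle shows that the
minimizing sets are the optimal configurations for $(\alpha,A)$, and that
\begin{equation}\label{eqdict}
\Lambda_\Omega(\alpha,A)=\Theta\rho_+,\qquad
\Lambda_\Omega(\alpha,A)-\alpha=\Theta\rho_-.
\end{equation}
So (P) corresponds to $\alpha\le\abar_\Omega(A)$ and (H) to
$\alpha>\abar_\Omega(A)$.

It is shown in [CGIKO] that the optimal configuration is unique in a ball, and
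that uniqueness fails in thin annuli and in dumbbells. Conjecture 1 of that
paper asserts that for convex $\Omega$ the set $D$ is unique and
$\Omega\setminus D$ is convex, at least if $\alpha\le\abar_\Omega(A)$. Our main
result concerns the first assertion.

\begin{theorem}\label{thmain}
Let $\Omega\subset\R^2$ be a bounded convex domain and let $0<A<|\Omega|$. There
is $\alpha_0=\alpha_0(\Omega,A)<\abar_\Omega(A)$ such that the following holds for
all $\alpha>\alpha_0$, in particular for all $\alpha\ge\abar_\Omega(A)$.
\begin{enumerate}
\item[(a)] There is exactly one optimal configuration $D$.
\item[(b)] Its eigenfunction has exactly one critical point, a nondegenerate
maximum. The set $\Omega\setminus D$ is a Jordan domain with real analytic
boundary, and $D$ is connected.
\end{enumerate}
\end{theorem}

\begin{cor}\label{corPH}
Let $\Omega$ and $A$ be as in Theorem \ref{thmain}.
\begin{enumerate}
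\item[(a)] Problem (H) has exactly one solution for all $\rho_-<0<\rho_+$.
\item[(b)] Problem (P) has exactly one solution if
$0\le\rho_-/\rho_+<\eps(\Omega,A)$, where $\eps(\Omega,A)>0$.
\item[(c)] These solutions are invariant under every isometry of $\Omega$.
\end{enumerate}
\end{cor}

To prove Theorem \ref{thmain} we let the domain vary. Fix $a>0$ and $b\ge0$, put
$\alpha=a+b$, and define
$$B_E(v)=\int\big(|\nabla v|^2+bv^2\big)-\alpha\int_Ev^2,$$
$$m(\Omega)=\inf\{|E|:\ B_E(v)\le0\text{ for some }v\in H^1_0(\Omega),\ v\ne0\}.$$
If the growth rate is $a$ on favorable ground and $-b$ elsewhere, then
$m(\Omega)$ is the threshold amount of favorable ground needed for survival in
$\Omega$. Let $\mu_\Omega$ be the first Dirichlet eigenvalue of $-\Delta$. We call
a bounded convex plane domain \emph{admissible} if $\mu_\Omega<a$.

\begin{theorem}\label{thBM}
If $\Omega_0,\Omega_1$ are admissible and $0<s<1$, then
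$$m\big((1-s)\Omega_0+s\Omega_1\big)\le(1-s)\,m(\Omega_0)+s\,m(\Omega_1).$$
Equality holds only if $\Omega_1$ is a translate of $\Omega_0$.
\end{theorem}

The condition $b\ge0$ corresponds to $\alpha\ge\abar_\Omega(A)$. It is sharp,
since the inequality fails for every $b\in(-a,0)$ (Proposition
\ref{propsharp}).

If $\Omega$ is admissible, then $\Lambda_\Omega(\alpha,A)=a$ for exactly one
$A\in(0,|\Omega|)$, and $m(\Omega)=|\Omega|-A$. A \emph{ground state} of $\Omega$
is the eigenfunction $u$ of an optimal pair for these data, normalized so that
$t=1$. Its \emph{flux} $k_u$ is the measure on the unit circle $S^1$ given by
$$\int_{S^1}g\,dk_u=\frac12\int_{\partial\Omega}g(n)\,|\nabla u|^2\,ds,$$
where $n$ is the outer normal. We call a finite measure $k\ge0$ on $S^1$
\emph{balanced} if $\int\nu\,dk(\nu)=0$ and $k$ is not carried by a pair of
antipodal points. By Theorem \ref{thmain} the ground state is unique, so the
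flux is a function of $\Omega$.

\begin{theorem}\label{thMink}
The flux is a bijection from admissible domains, modulo translations, onto
balanced measures.
\end{theorem}

Theorem \ref{thmain} does not settle the whole conjecture. We do not prove that
$\Omega\setminus D$ is convex. Also, $\alpha_0$ is found by compactness, and
uniqueness in the plane for $\alpha\le\alpha_0$ is left open.

\medskip
The proof has three steps. Let $h_\Omega$ be the support function of $\Omega$.
\begin{enumerate}
\item We first consider only those domains which minimize
$\frac\alpha2m(\Omega)+\int h_\Omega\,dk$ for some measure $k$. There the boundary
may be moved as well as $D$, and this forces each directional derivative of a
ground state to have just two nodal domains. As a result, the direction
$\theta$ of $-\nabla u$ and the energy $P$ of the tangent one-dimensional
solution are global coordinates.
\item In the coordinates $(P,\theta)$ the problem becomes a degenerate elliptic
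equation on a cylinder, and $k$ determines its Dirichlet data. A sliding
argument with an explicit barrier shows that $k$ determines $\Omega$ and $u$.
\item Invariance of domain, applied to polygons, shows that every admissible
domain is of the kind considered in step 1.
\end{enumerate}

We now describe earlier work. Chanillo and Kenig [CK] proved that for almost
every $A$ the level $t$ does not depend on the $L^2$-normalized minimizer, and
they deduced uniqueness under additional hypotheses. The regularity of the free
boundary is studied in [CGK], [CK], [CKT] and [FMP]. For Problem (H) see [LLNP],
and see [FV] for small favorable sets. I know of no earlier uniqueness theorem
for (P) or (H) in general convex domains.

For $-\Delta u=u^p$ in convex plane domains, Lin [Li] proved that the least
energy solution is unique. This has recently been extended to all positive
solutions [CLPZZ], [BCDT]. These two papers also compare solutions having the
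same flux, and they are the closest in spirit to step 2. They and [Li] rely on
the scaling invariance of the power nonlinearity, which our equation lacks.
Related questions for vortex patches are treated in [CWW]. The variational
approach to Minkowski problems for the flux is due to Jerison [J]; see also
[CF]. The model for Theorem \ref{thBM} is the inequality of Brascamp and Lieb
[BL] for $\mu_\Omega$. The use of nodal lines of directional derivatives follows
Cabr\'e and Chanillo [CCh].

Section \ref{secbasic} contains basic facts about $m$ and about ground states.
Steps 1 and 2 are carried out in Sections \ref{secsupp} and \ref{secflux}.
Section \ref{secproofs} contains step 3 and the proofs of the results stated
above. Section \ref{secopen} discusses what remains open. The standard results
that we quote are listed in the Appendix as (F1)--(F4).

\section{Basic results}\label{secbasic}

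From now on a \emph{domain} is a nonempty bounded convex open subset of $\R^2$.
Convergence of domains refers to the Hausdorff distance. Functions in $H^1_0$
are extended by zero. Except in Subsection \ref{subbelow} and Section
\ref{secopen}, the numbers $a>0$, $b\ge0$ and $\alpha=a+b$ are fixed.

\subsection{Dependence of $m$ on the domain}

\begin{lem}\label{lemm}
\begin{enumerate}
\item[(a)] The function $m$ is nonincreasing under inclusion and lower
semicontinuous. It is continuous at admissible domains, and it is finite exactly
when $\mu_\Omega\le a$.
\item[(b)] If $\mu_\Omega=a$, then $(m(r\Omega)-m(\Omega))/(r-1)\to-\infty$ as
$r\downarrow1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put
$$L(\Omega,s)=\min\{B_E(v):\ v\in H^1_0(\Omega),\ \|v\|_2=1,\ |E|\le s\}
=\Lambda_\Omega(\alpha,(|\Omega|-s)_+)-a.$$
This function is nonincreasing in $\Omega$. It is continuous along dilations,
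because $\Lambda_{r\Omega}(\alpha,r^2A)=r^{-2}\Lambda_\Omega(r^2\alpha,A)$. Hence
it is jointly continuous. It decreases strictly for $0\le s\le|\Omega|$, with
final value $\mu_\Omega-a$. Since $m(\Omega)=\inf\{s\ge0:L(\Omega,s)\le0\}$, the
assertions follow.

(b) Here $m(\Omega)=|\Omega|$. Fix $C>0$. Let $\psi$ be the normalized first
eigenfunction of $-\Delta$ on $r\Omega$, and let $D$ be its sublevel set of area
$C(r-1)$. Then $\int_D\psi^2=o(r-1)$. So
$\lambda_{r\Omega}(\alpha,D)\le ar^{-2}+o(r-1)\le a$ for $r$ near $1$, and
therefore $m(r\Omega)\le r^2|\Omega|-C(r-1)$.
\end{proof}

\subsection{Regularity of the free boundary}

Let $u$ be a ground state of an admissible domain $\Omega$. Put
$$E=\{u>1\},\qquad\Gamma=\{u=1\},\qquad q=|\nabla u|.$$
Then $|E|=m(\Omega)$ and $-\Delta u=f(u)$, where
$$F(s)=-\frac b2s^2+\frac\alpha2(s^2-1)_+,\qquad
f(s)=\begin{cases}-bs,&|s|\le1,\\ as,&|s|>1.\end{cases}$$
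The regularity of $u$ is described in (F1), and $u$ is real analytic in
$\Omega\setminus\Gamma$. We note that
\begin{equation}\label{eqarc}
\text{the trace of $q$ does not vanish identically on any open arc of
$\partial\Omega$.}
\end{equation}
Otherwise $u$ would solve $\Delta u=bu$ across the arc and vanish on one side of
it.

The next lemma adapts to $\alpha\ge\abar_\Omega(A)$ an argument from [CKT]; see
also [MW].

\begin{lem}\label{lemreg}
We have $q>0$ on $\Gamma$.
\end{lem}

\begin{proof}
Let $\Gamma^*=\Gamma\cap\{q>0\}$. Since $u$ is superharmonic in $E$, Hopf's lemma
shows that $\Gamma^*$ is dense in $\partial E$.

Take $\phi\in C_c^\infty(\Omega)$ and $\zeta\in C_c^\infty(\Omega\cap\{q>0\})$, with
$0\le\zeta\le1$ and $\zeta\not\equiv0$ on $\Gamma^*$. For small $\eps$ choose
$c_\eps\in[\min\phi,\max\phi]$ so that
$E_\eps=\{u+\eps\zeta(\phi-c_\eps)>1\}$ has area $|E|$. Then $c_\eps$ tends to the
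mean $\bar\phi$ of $\phi$ with respect to $\zeta\,ds/q$ on $\Gamma^*$. Put
$\xi=\zeta(\phi-\bar\phi)$. Optimality and the coarea formula give
\begin{align*}
0\le B_{E_\eps}(u+\eps\phi)
&=\eps^2B_E(\phi)-\alpha\int(\chi_{E_\eps}-\chi_E)\big((u+\eps\phi)^2-1\big)\\
&=\eps^2\Big(B_E(\phi)-\alpha\int_{\Gamma^*}(2\phi\xi-\xi^2)\frac{ds}q\Big)+o(\eps^2).
\end{align*}
Hence $\alpha\int_{\Gamma^*}\zeta(\phi-\bar\phi)^2\,ds/q\le B_E(\phi)$.

We claim that $\int_{\Gamma^*}ds/q<\infty$. If not, there is $x_0\in\Gamma$ such
that the integral diverges in each neighborhood of $x_0$. Let $\phi=1$ near $x_0$
and let $\zeta\uparrow1$. Then necessarily $\bar\phi\to1$, so
$\alpha\int_{\Gamma^*}(\phi-1)^2ds/q\le B_E(\phi)$. But such $\phi$ can be chosen
with arbitrarily small support and $H^1$ norm. This is a contradiction.

A noncompact component of $\Gamma^*$ would accumulate at a critical point. At
distance $r$ from that point we have $q\le Cr\log(1/r)$ by (F1), so the integral
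would diverge. Thus each component is a closed curve. If its length is $\ell$,
then $\int q\,ds\le C\ell^2$ along it, by the divergence theorem and the
isoperimetric inequality. So $\int ds/q\ge1/C$ along it. Therefore there are
only finitely many components, and $\Gamma^*=\partial E$.

Finally, $u$ is subharmonic and at most $1$ in $\Omega\setminus\overline E$. It is
not constant in any component of this set, since the boundary of such a
component lies in $\Gamma^*\cup\partial\Omega$. Hence $u<1$ there, and
$\Gamma=\Gamma^*$.
\end{proof}

Thus $\Gamma$ is a finite union of closed $C^1$ curves. If $g_\eps\to g$ locally
uniformly and $g$ is continuous, then, as measures in $\Omega$,
\begin{equation}\label{eqlin}
\frac{\chi_{\{u+\eps g_\eps>1\}}-\chi_E}\eps\rightharpoonup g\,\frac{ds|_\Gamma}q,
\qquad\frac{f(u+\eps g_\eps)-f(u)}\eps\rightharpoonup g\,V,
\end{equation}
where $V=(\alpha\chi_E-b)\,dx+\alpha\,ds|_\Gamma/q$. The bilinear form
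$$Q(\phi,\psi)=\int_\Omega\nabla\phi\cdot\nabla\psi-\int_\Omega\phi\psi\,dV$$
is continuous on $H^1(\Omega)$. For a unit vector $e$ write $u_e=e\cdot\nabla u$.
Taking difference quotients in the equation, we get
\begin{equation}\label{eque}
Q(u_e,\phi)=0\qquad\text{for all }\phi\in H^1_0(\Omega).
\end{equation}
On each component of $\Gamma$ the gradient of $u$ takes every direction.
Therefore
\begin{equation}\label{eqsigns}
\text{$u_e$ takes both signs in each component of $\Omega\setminus\Gamma$.}
\end{equation}
In particular $u_e$ does not vanish on any open set.

\subsection{An upper bound for $m$}

Put
$$J(v)=\int\Big(\frac12|\nabla v|^2-F(v)\Big),\qquad
N(v)=B_{\{v^2>1\}}(v)=2J(v)-\alpha|\{v^2>1\}|.$$
Then $N(u)=0$ and $J(u)=\frac\alpha2m(\Omega)$.

\begin{lem}\label{lemupper}
Let $v_\eps\in H^1_0(\Omega_\eps)$ be uniformly Lipschitz functions on domains
$\Omega_\eps$. Suppose that $v_\eps\to u$ uniformly and $N(v_\eps)\to0$. Then for
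small $\eps$
$$\frac\alpha2m(\Omega_\eps)\le J(v_\eps)+C\,N(v_\eps)^2.$$
\end{lem}

\begin{proof}
Write $v=v_\eps$. The function $j(\sigma)=J(\sqrt\sigma\,v)$ is concave, with left
derivative $\frac12B_{\{\sigma v^2>1\}}(v)$. The coarea formula and the
isoperimetric inequality give $|\{s<v<s'\}|\ge c(s'-s)$ for $s<s'$ near $1$. So
$j''\le-c'<0$ in a fixed neighborhood of $1$. Therefore $j$ attains its maximum
at some $\sigma$ near $1$, and $j(\sigma)\le J(v)+CN(v)^2$.

Let $w=\sqrt\sigma\,v$. Since $0$ lies between the one-sided derivatives of $j$ at
$\sigma$, there is a set $E'$ with $\{w^2>1\}\subset E'\subset\{w^2\ge1\}$ and
$B_{E'}(w)=0$. Then $j(\sigma)=\frac\alpha2|E'|\ge\frac\alpha2m(\Omega_\eps)$.
\end{proof}

\section{Supported domains}\label{secsupp}

We say that a finite measure $k\ge0$ on $S^1$ \emph{supports} $\Omega$ if
\begin{equation}\label{eqsupp}
\frac\alpha2m(\Omega)+\int h_\Omega\,dk\le
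\frac\alpha2m(\Omega')+\int h_{\Omega'}\,dk\qquad\text{for all domains }\Omega'.
\end{equation}
Comparison with translates of $\Omega$ gives $\int\nu\,dk=0$. Comparison with
dilates shows, by Lemma \ref{lemm}, that $\Omega$ is admissible. Throughout this
section $k$ supports $\Omega$, and $u$ is any ground state of $\Omega$.

\subsection{First variation}

\begin{lem}\label{lemflux}
We have $k_u=k$, and $k$ is balanced.
\end{lem}

\begin{proof}
Assume $0\in\Omega$ and let $g\in C(S^1)$. For $x\in\partial\Omega$ let
$\varphi^*(x)$ be the minimum of $g(\nu)/h_\Omega(\nu)$ over the outer unit normals
$\nu$ at $x$. This function is bounded and lower semicontinuous. Take
$\varphi\in C_c^\infty(\R^2)$ with $\varphi\le\varphi^*$ on $\partial\Omega$. For
small $\eps>0$ let $\Psi_\eps(x)=(1+\eps\varphi(x))x$, let
$v_\eps=u\circ\Psi_\eps^{-1}$, and let $\Omega_\eps$ be the convex hull of
$\Psi_\eps(\Omega)$.

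The quotients $(h_{\Omega_\eps}-h_\Omega)/\eps$ are uniformly bounded, and their
upper limit is at most $g$ at each point. Moreover $N(v_\eps)=O(\eps)$. The
Rellich identity, which is valid by (F1), gives
$$J(v_\eps)=J(u)-\frac\eps2\int_{\partial\Omega}q^2\varphi\,h_\Omega(n)\,ds+O(\eps^2).$$
So Lemma \ref{lemupper} and \eqref{eqsupp} yield
$\frac12\int_{\partial\Omega}q^2\varphi\,h_\Omega(n)\,ds\le\int g\,dk$. Letting
$\varphi\uparrow\varphi^*$ we obtain $\int g\,dk_u\le\int g\,dk$. The same holds
for $-g$, so $k_u=k$. By \eqref{eqarc} this measure is balanced.
\end{proof}

\subsection{Nodal domains of the derivatives}

\begin{lem}\label{lemnodal}
For every unit vector $e$ the set $\{u_e>0\}$ is connected, and its closure meets
$\partial\Omega$.
\end{lem}

\begin{proof}
\emph{Step 1: a second variation.} Let $v_+$ and $v_-$ be the maximum and the
minimum of $u$ and $u(\cdot+\eps e)$. Let $\Omega_+$ be the convex hull of
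$\Omega\cup(\Omega-\eps e)$, and let $\Omega_-=\Omega\cap(\Omega-\eps e)$. Then
$v_\pm\in H^1_0(\Omega_\pm)$, and
$$J(v_+)+J(v_-)=2J(u),\qquad N(v_+)+N(v_-)=0.$$
Since $h_{\Omega_+}+h_{\Omega_-}\le2h_\Omega-\eps\,e\cdot\nu$, inequality
\eqref{eqsupp} gives
\begin{equation}\label{eqmpm}
m(\Omega_+)+m(\Omega_-)\ge2m(\Omega).
\end{equation}
The integrand of $N(u)$ has bounded variation on $\R^2$, by (F1) and Lemma
\ref{lemreg}. So $N(v_+)=O(\eps)$. We let $\eps\downarrow0$ along a sequence for
which $N(v_+)/\eps$ has a limit $\gamma$.

Let $\phi\in C_c^\infty(\Omega)$ satisfy
\begin{equation}\label{eqconstr}
\alpha\int_\Gamma\phi\,\frac{ds}q=\gamma,
\end{equation}
and put $w_\pm=v_\pm\pm\eps\phi$. The equation for $u$ gives
$J(w_\pm)-J(v_\pm)=o(\eps)$. So $N(w_\pm)=o(\eps)$ by \eqref{eqlin} and
\eqref{eqconstr}. Lemma \ref{lemupper} and \eqref{eqmpm} now show that
$J(w_+)+J(w_-)-2J(u)\ge-o(\eps^2)$. The left side equals
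$$\eps\int\nabla(v_+-v_-)\cdot\nabla\phi+\eps^2\int|\nabla\phi|^2
-\eps\int_0^1\!\!\int\phi\,\big(f(v_++s\eps\phi)-f(v_--s\eps\phi)\big)\,dx\,ds.$$
The quotients $(v_\pm-u)/\eps$ converge locally uniformly, and
$(v_+-v_-)/\eps\to|u_e|$ in $H^1_{\rm loc}$. Dividing by $\eps^2$ and using
\eqref{eqlin}, we find
\begin{equation}\label{eqsecond}
Q(|u_e|,\phi)+Q(\phi,\phi)\ge0.
\end{equation}
By density this holds for all $\phi\in H^1_0(\Omega)$ which satisfy
\eqref{eqconstr}.

\emph{Step 2.} Let $I$ be the open arc of $\partial\Omega$ on which all outer
normals satisfy $e\cdot n<0$. By (F2), $u_e>0$ in $\Omega$ near each point of $I$.
So a single component $U_0$ of $\{u_e>0\}$ contains a neighborhood of $I$ in
$\Omega$. On $\partial\Omega\setminus I$ the trace $u_e=-q\,e\cdot n$ is
nonpositive.

Suppose that there is another component $U$. Then $\psi=u_e\chi_U$ belongs to
$H^1(\Omega)$ and has zero trace. By \eqref{eque},
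$$Q(\psi,\psi)=Q(|u_e|,\psi)=Q(u_e,\psi)=0.$$
The set $U$ meets $\Gamma$. Otherwise $B_E(\psi)=Q(\psi,\psi)=0$, and $\psi$ would be
a multiple of the first eigenfunction $u$. So $\phi=-c\psi$ satisfies
\eqref{eqconstr} for some $c\in\R$, and it gives equality in \eqref{eqsecond}.

Vary this $\phi$ by functions supported away from $\Gamma$. It follows that
$w=|u_e|-2c\psi$ solves $-\Delta w=(\alpha\chi_E-b)w$ in $\Omega\setminus\Gamma$, so
$w$ is analytic there. Now $w=-u_e$ wherever $u_e<0$. By \eqref{eqsigns},
$w=-u_e$ in all of $\Omega\setminus\Gamma$. But $w=u_e>0$ in $U_0$, which is a
contradiction.
\end{proof}

\subsection{Global coordinates}

Put $P=\frac12q^2+F(u)$. Where $q>0$ write
$$\nabla u=-q\nu,\qquad\nu=(\cos\theta,\sin\theta),\qquad
\tau=(-\sin\theta,\cos\theta).$$
We identify $\nu\in S^1$ with $\theta$. Since
$q^2\nabla\theta=u_{x_1}\nabla u_{x_2}-u_{x_2}\nabla u_{x_1}$, the equation for $u$
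gives the classical identities (compare [Fa])
\begin{equation}\label{eqCR}
\partial_\nu P=-q^2\partial_\tau\theta,\qquad
\partial_\tau P=q^2\partial_\nu\theta\qquad\text{a.e.\ in }\{q>0\}.
\end{equation}

\begin{prop}\label{prophodo}
The function $u$ has exactly one critical point $x_*$, a nondegenerate maximum.
Let $P_*=P(x_*)$. Then $(P,\theta)$ maps $\Omega\setminus\{x_*\}$ homeomorphically
onto an open set of the form
$$\calU=\{(P,\theta):\ p(\theta)<P<P_*\},\qquad0\le p(\theta)\le\sup p<P_*.$$
Away from $\Gamma$ this map is an analytic diffeomorphism.
\end{prop}

\begin{proof}
Both $\{u_e>0\}$ and $\{u_e<0\}$ are connected. By the Jordan curve theorem, no
point is the vertex of four sectors in which the signs of $u_e$ alternate. Hence
$\nabla u_e\ne0$ at the zeros of $u_e$ outside $\Gamma$. It follows that all
critical points of $u$ are nondegenerate, and that $\nabla\theta\ne0$ at the other
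points of $\Omega\setminus\Gamma$.

By \eqref{eqCR}, $\theta+iP$ is locally quasiregular in $\{q>0\}$. It is not
constant on any open set. Near a point $x_0$ with $q(x_0)>0$, the function
$\theta-\theta(x_0)$ has the sign of $u_e$ for a suitable $e$. So there are no
branch points, and $(P,\theta)$ is a local homeomorphism by (F3).

Consequently $\{u_e=0\}$ is a relatively closed one-dimensional topological
submanifold of $\Omega$. Its complement has two components, and both reach
$\partial\Omega$. So it is a single open arc whose ends tend to $\partial\Omega$.
Orient it so that $\{u_e>0\}$ lies on its left. It passes through all critical
points. If there were two of them, the compact subarc joining them would vary
continuously with $e$, so their order on the arc would not depend on $e$. But
replacing $e$ by $-e$ reverses the order. Hence the maximum point $x_*$ is the
only critical point.

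Near $x_*$ we have $q\asymp|x-x_*|$ and
\begin{equation}\label{eqcenter}
P=P_*-\tfrac12\det D^2u(x_*)\,|x-x_*|^2+O(|x-x_*|^3).
\end{equation}
On the two halves of $\{u_e=0\}\setminus\{x_*\}$ the vector $\nu$ takes opposite
constant values. So each level set of $\theta$ is one arc from $x_*$ to
$\partial\Omega$. Along it $P$ is locally injective, hence strictly decreasing.
Its limit $p(\theta)$ is nonnegative, since $P\ge F(u)$ and $F(u)\to0$ at
$\partial\Omega$. Finally $\sup p<P_*$ by \eqref{eqcenter}.
\end{proof}

\section{The flux determines the solution}\label{secflux}

\subsection{An inequality for one-dimensional solutions}

For $P>0$ let $s_P$ be the positive root of $F(s)=P$, and put
$q_s=\sqrt{2(P-F(s))}$. For $0\le u<s_P$ write $q=q_u$ and define
$$R(P,u)=\int_0^uq_s\,ds,\qquad T(P,u)=\int_0^uq_s^{-1}\,ds,\qquad
S(P,u)=\int_0^uq_s^{-3}\,ds.$$
At fixed $u$ we have $\partial_PR=T$ and $\partial_PT=-S$. Let
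$R_\infty(P)=R(P,s_P)$. The function $S(P,\cdot)$ maps $[0,s_P)$ onto $[0,\infty)$.
So the relations
$$\frac{R(P,u)}P=r\big(P,\,P\,S(P,u)\big),\qquad r_\infty(P)=\frac{R_\infty(P)}P$$
define $C^1$ functions $r(P,\sigma)$ and $r_\infty(P)$ for $P>0$, $\sigma\ge0$. For
$\kappa\ge1$ put
$$\delta_\kappa(P)=r_\infty(P/\kappa)-r_\infty(P).$$

\begin{lem}\label{lem1d}
Let $\kappa>1$.
\begin{enumerate}
\item[(a)] The function $\sqrt P\,\delta_\kappa(P)$ is positive and has negative
derivative.
\item[(b)] The function $r$ is increasing in $\sigma$ and nonincreasing in $P$, and
$$r(P/\kappa,\sigma+d/4)\ge r(P,\sigma)+d\qquad\text{whenever }0\le d\le\delta_\kappa(P).$$
\end{enumerate}
\end{lem}

\begin{proof}
Implicit differentiation gives $r_\sigma=q^4/P^2$ and $r_P=-G/P^2$, where
$$G=\int_0^u\big(q_s-Pq_s^{-1}\big)\,ds+q^4\int_0^u\big(q_s^{-3}-3Pq_s^{-5}\big)\,ds.$$
Write $\chi=\chi_{\{s>1\}}$. From $sf(s)=2F(s)+\alpha\chi$ we get
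$$(sq_s)'=2q_s-(2P+\alpha\chi)q_s^{-1},\qquad
(sq_s^{-3})'=-2q_s^{-3}+3(2P+\alpha\chi)q_s^{-5}.$$
Hence $G=0$ for $u\le1$, and for $u>1$
$$G=\frac\alpha2\Big(\int_1^uq_s^{-1}ds+3q^4\int_1^uq_s^{-5}ds\Big)>0.$$
This proves the monotonicity of $r$. The first identity also gives
$r_\infty'=-\beta/P^2$, with $\beta=\frac\alpha2\int_1^{s_P}q_s^{-1}ds$.

For $s\ge1$ substitute $\sqrt a\,s=\sqrt{2P+\alpha}\,\cos t$, so that
$q_s=\sqrt{2P+\alpha}\,\sin t$. Let $t_1$ and $t_u$ correspond to $s=1$ and $s=u$.
Then
\begin{equation}\label{eqbeta}
\beta(P)=\frac{\alpha\,t_1}{2\sqrt a},\qquad t_1=\arctan\sqrt{\frac{2P+b}a},
\end{equation}
and for $u>1$
$$G=\frac\alpha{2\sqrt a}\Big(t_1-t_u+3\sin^4t_u\int_{t_u}^{t_1}\frac{dt}{\sin^4t}\Big).$$
Since $t\cot t\le1$, we have
$$\frac{t_u}{\sin^4t_u}-\frac{t_1}{\sin^4t_1}
=\int_{t_u}^{t_1}\frac{4t\cot t-1}{\sin^4t}\,dt\le3\int_{t_u}^{t_1}\frac{dt}{\sin^4t}.$$
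Therefore
\begin{equation}\label{eqG}
G\ge\beta\Big(1-\frac{q^4}{(2P+b)^2}\Big)\qquad\text{for }u>1.
\end{equation}

Now we use $b\ge0$. By \eqref{eqbeta} the function $\beta(P)/\sqrt P$ has negative
derivative. This implies (a), because
$$\sqrt P\,\delta_\kappa(P)=\int_{1/\kappa}^1\frac{\beta(yP)}{\sqrt{yP}}\,y^{-3/2}\,dy.$$
Next, $G\ge\beta(1-q^4/4P^2)$ for all $u$. For $u>1$ this follows from \eqref{eqG},
and for $u\le1$ it follows from $q^2=2P+bu^2\ge2P$. Since also $G\ge0$, we get
\begin{equation}\label{eqdiff}
r_P\le\vartheta\,r_\infty'\,\big(1-\tfrac14r_\sigma\big)\qquad\text{for }0\le\vartheta\le1.
\end{equation}
Take $\vartheta=d/\delta_\kappa(P)$. By \eqref{eqdiff} the function
$$y\mapsto r\Big(y,\ \sigma+\tfrac\vartheta4\big(r_\infty(y)-r_\infty(P)\big)\Big)
-\vartheta\,r_\infty(y)$$
is nonincreasing on $[P/\kappa,P]$. Comparing its end values gives (b).
\end{proof}

\subsection{The equation on the cylinder}

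Let $k$ support $\Omega$, and let $u$ be a ground state. By Proposition
\ref{prophodo} we may regard $u$ as a function on $\calU$. Extend it by zero to
the cylinder $(0,P_*)\times S^1$. If points of $\calU$ approach a point of the
cylinder outside $\calU$, or approach $\{P=0\}$, then their preimages approach
$\partial\Omega$. So the extension is continuous, and it tends to zero uniformly
as $P\to0$.

From now on $R$ and $S$ also denote the continuous functions $R(P,u(P,\theta))$
and $S(P,u(P,\theta))$ on the cylinder. Thus $\calU=\{S>0\}$. By
\eqref{eqcenter}, as $P\to P_*$,
\begin{equation}\label{eqtop}
S=O\big((P_*-P)^{-1/2}\big),\qquad R_\infty(P)-R=O\big((P_*-P)^{3/2}\big).
\end{equation}

Let $M=\partial_\theta^2+1$, and let $\Pi$ be the orthogonal projection onto the
span of $\cos\theta$ and $\sin\theta$. Let $H$ be the solution of $MH=k$, $\Pi H=0$.
By Lemma \ref{lemflux} and (F4), $H>0$.

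\begin{lem}\label{lemW}
There is a continuous function $W$ on $[0,P_*]\times S^1$ with the following
properties.
\begin{enumerate}
\item[(a)] $W_{PP}=S$ for $0<P<P_*$.
\item[(b)] For each $P\in(0,P_*)$ we have $MW\ge-R$ in the sense of distributions
in $\theta$. Equality holds on the open set $\{\theta:S(P,\theta)>0\}$.
\item[(c)] $W(0,\cdot)=H$ and $W(P_*,\cdot)=-R_\infty(P_*)$.
\item[(d)] The mean of $W(P,\cdot)$ is $-R_\infty(P)+o(P_*-P)$ as $P\to P_*$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the one-form $\eta=\tau\cdot dx$ on $\Omega\setminus\{x_*\}$. We have
$\nu\cdot dx=-du/q$. Together with \eqref{eqCR} this gives
\begin{equation}\label{eqforms}
dP\wedge\eta=q\,du\wedge d\theta,\qquad d\theta\wedge\eta=-q^{-3}du\wedge dP,
\qquad d\eta=-q^{-1}du\wedge d\theta.
\end{equation}
For $\varphi\in C_c^\infty((0,P_*)\times S^1)$ put
$$\omega=\varphi\,\eta+\omega',\qquad
\omega'=(T\varphi-R\varphi_P)\,d\theta+S\varphi_\theta\,dP.$$
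This form vanishes near $x_*$. Since $P$ and $\theta$ are locally in $W^{1,4}$, we
may compute $d\omega$ weakly by the usual rules. By \eqref{eqforms} the terms
containing $du$ cancel, and
$$d\omega=(R\varphi_{PP}+S\,M\varphi)\,d\theta\wedge dP.$$

Near $\partial\Omega$ the function $q$ is bounded below on the support of
$\omega$. So the coefficients of $\varphi\eta$ lie in $H^1(\Omega)$, and
$|\omega'|\le Cu\,(1+|D^2u|)$ near $\partial\Omega$. Since
$u\le C\operatorname{dist}(\cdot,\partial\Omega)$ and $D^2u\in L^1$, a cutoff
argument gives $\int_\Omega d\omega'=0$. Also
$d\theta\wedge dP=q^2|\nabla\theta|^2dx_1\wedge dx_2$. By Stokes' theorem and (F3),
\begin{equation}\label{eqweak}
\iint(R\varphi_{PP}+S\,M\varphi)\,dP\,d\theta
=\int_{\partial\Omega}\varphi(\tfrac12q^2,n)\,ds.
\end{equation}
If $\varphi$ is supported in $\calU$, then $\omega$ has compact support in $\Omega$,
and both sides vanish. Moreover $P$ stays away from $P_*$ near $\partial\Omega$.
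Hence $\frac12q^2\le p(n)$ almost everywhere on $\partial\Omega$.

Define measures $k_P\ge0$ by
$\int g\,dk_P=\int_{\partial\Omega}g(n)(\frac12q^2-P)_+\,ds$. By what we have just
shown, $k_P$ vanishes on $\{\theta:S(P,\theta)>0\}$. Put
$$W(P,\theta)=-R_\infty(P_*)+R_\infty'(P_*)(P_*-P)+\int_P^{P_*}(y-P)\,S(y,\theta)\,dy.$$
For $g\in C^\infty(S^1)$ the function
$$P\mapsto\int(W\,Mg+Rg)\,d\theta-\int g\,dk_P$$
is affine by \eqref{eqweak}. It is $o(P_*-P)$ by \eqref{eqtop}, so it vanishes.
Thus
\begin{equation}\label{eqMW}
MW=k_P-R.
\end{equation}
We now have (a), (b), (d) and the second part of (c).

As $P\to0$, the right side of \eqref{eqMW} tends to $k_u=k$ in total variation.
By (F4), $W-\Pi W\to H$ uniformly. In particular the mean of $W$ stays bounded.
Since $S\ge0$, this gives $\iint yS\,dy\,d\theta<\infty$. So $\Pi W$ converges as
well, to some function $\ell(\theta)$. Subtracting $(1-P/P_*)\ell$ from $W$ yields
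(c) and preserves the other properties.
\end{proof}

\subsection{Comparison of two solutions}

\begin{prop}\label{propuniq}
Suppose that $k$ supports both $\Omega_1$ and $\Omega_2$, and let $u_i$ be a ground
state of $\Omega_i$. Then $(\Omega_2,u_2)$ is a translate of $(\Omega_1,u_1)$.
\end{prop}

\begin{proof}
Let $W_i,R_i,S_i$ belong to $u_i$, and let $P_i$ be the corresponding value of
$P_*$. We may assume that $\kappa_0=P_2/P_1\ge1$. For $\kappa\ge\kappa_0$ define on
$[0,P_2]\times S^1$
$$Z_\kappa(P,\theta)=\kappa W_1(P/\kappa,\theta)+g_\kappa(P)-W_2(P,\theta)
-\frac P{P_2}\,\ell_\kappa(\theta),$$
where
$$g_\kappa(P)=\sqrt{PP_2}\;\delta_\kappa(P_2),\qquad
\ell_\kappa=\kappa\,\Pi W_1(P_2/\kappa,\cdot).$$

\emph{Step 1: boundary values.} We have
$$Z_\kappa(0,\cdot)=(\kappa-1)H,\qquad
Z_\kappa(P_2,\cdot)=\kappa\,(1-\Pi)\big(W_1(P_2/\kappa,\cdot)+R_\infty(P_2/\kappa)\big).$$
Both functions are positive for $\kappa>\kappa_0$. For the second this follows
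from (F4), because $M(W_1+R_\infty)\ge R_\infty-R_1>0$. As $\kappa\to\infty$,
$(Z_\kappa-g_\kappa)/\kappa\to H$ uniformly, and so $\min Z_\kappa\to\infty$.

\emph{Step 2: sliding.} Fix $\kappa_1>\kappa_0$. For small $\eps>0$ the function
$Z=Z_\kappa-\eps P$ is positive on both boundary circles for all
$\kappa\ge\kappa_1$. It is positive everywhere for large $\kappa$. Suppose that it
is not positive everywhere for some $\kappa\ge\kappa_1$. For the largest such
$\kappa$ it has minimum zero, attained at an interior point $(P,\theta)$. Put
$$\sigma_1=\frac P\kappa\,S_1(P/\kappa,\theta),\qquad\sigma_2=P\,S_2(P,\theta),
\qquad d=\frac{g_\kappa(P)}P.$$
By Lemma \ref{lem1d}(a), $0<d\le\delta_\kappa(P)$. The inequality $Z_{PP}\ge0$ reads
\begin{equation}\label{eqsigma}
\sigma_1\ge\sigma_2-Pg_\kappa''(P)=\sigma_2+d/4.
\end{equation}
In particular $S_1(P/\kappa,\theta)>0$. By Lemma \ref{lemW}(b), near $\theta$ we have
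$$MZ(P,\cdot)\le-\kappa R_1(P/\kappa,\cdot)+g_\kappa(P)+R_2(P,\cdot)-\eps P.$$
The right side is continuous. By \eqref{eqsigma} and Lemma \ref{lem1d}(b), its
value at $\theta$ is
$$P\,\big[-r(P/\kappa,\sigma_1)+d+r(P,\sigma_2)-\eps\big]\le-\eps P.$$
Since $Z\ge0$, the function $Z(P,\cdot)$ is therefore strictly concave near its
minimum point $\theta$. This is impossible. Letting $\eps\to0$ and then
$\kappa_1\to\kappa_0$, we get $Z_{\kappa_0}\ge0$.

\emph{Step 3: conclusion.} By Lemma \ref{lemW}(d), the mean of
$Z_{\kappa_0}(P,\cdot)$ is
$$g_{\kappa_0}(P)-P\,\delta_{\kappa_0}(P)+o(P_2-P).$$
If $\kappa_0>1$, this is negative for $P$ slightly less than $P_2$, by Lemma
\ref{lem1d}(a). Hence $\kappa_0=1$, and $Z_1\ge0$ means that $W_1\ge W_2$. By
symmetry $W_1=W_2$. So $S_1=S_2$, and $u_1=u_2$ as functions of $(P,\theta)$.

In $\calU\setminus\{u=1\}$, formulas \eqref{eqforms} give
$$dx=-q^{-1}\nu\,du+\tau\,\big(q\,u_P\,d\theta-q^{-3}u_\theta\,dP\big).$$
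So the two inverse coordinate maps differ by a constant vector on each of the
two components of this set. By continuity the two vectors are equal.
\end{proof}

\section{Uniqueness in convex domains}\label{secproofs}

\subsection{The range $\alpha\ge\abar_\Omega(A)$}

\begin{lem}\label{lemcomp}
\begin{enumerate}
\item[(a)] Every balanced measure $k$ supports some domain. If $k_j\to k$ weakly
and $k_j$ supports $\Omega_j$, then after translations a subsequence of
$\Omega_j$ converges to a domain supported by $k$.
\item[(b)] If $k_j$ supports $\Omega_j$ and $\Omega_j$ converges to an admissible
domain $\Omega$, then a subsequence of $k_j$ converges weakly to a measure which
supports $\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have
$\int h_\Omega\,dk\ge\frac12\operatorname{diam}\Omega\cdot\min_e\int|e\cdot\nu|\,dk$,
and the minimum is positive. If $m(\Omega)<\infty$, then $\mu_\Omega\le a$, so the
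width of $\Omega$ is at least $\pi/\sqrt a$. Both assertions now follow from
Blaschke's selection theorem and the lower semicontinuity of $m$.

(b) Assume $0\in\Omega$, and choose $r<1$ so that $r\Omega$ is admissible. By
\eqref{eqsupp}, $(1-r)\int h_{\Omega_j}dk_j\le\frac\alpha2m(r\Omega_j)$. The right
side is bounded, so the masses of the $k_j$ are bounded. Now pass to the limit in
\eqref{eqsupp}.
\end{proof}

\begin{prop}\label{propall}
Every admissible domain is supported by some measure.
\end{prop}

\begin{proof}
By Lemma \ref{lemcomp}(b) it is enough to consider polygons. Let
$\nu_1,\dots,\nu_N$ be the outer normals of a convex polygon, and put
$$\calC=\Big\{l\in(0,\infty)^N:\ \sum l_i\nu_i=0\Big\}.$$
This is an open convex cone in a space of dimension $N-2$. We use it in two ways.
It parametrizes the polygons $\Omega_l$ with these normals, modulo translations,
by their side lengths. It also parametrizes the balanced measures
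$\sum k_i\delta_{\nu_i}$ with all $k_i>0$.

Let $\calC'\subset\calC$ be the open set of admissible polygons. It is connected.
Indeed, it is invariant under multiplication by numbers greater than $1$, and it
contains a large multiple of any compact subset of $\calC$.

Each $k\in\calC$ supports exactly one domain up to translation, by Lemma
\ref{lemcomp}(a) and Proposition \ref{propuniq}. The intersection of its
supporting half-planes with normals $\nu_i$ is supported by $k$ as well, so it is
the same domain. Since its flux is $k$, all $N$ sides are present. This defines a
map $\Phi:\calC\to\calC'$.

The map $\Phi$ is continuous by Lemma \ref{lemcomp}(a), and it is injective by
Lemma \ref{lemflux}. By Brouwer's theorem on invariance of domain, its image is
open. Suppose that $\Phi(k_j)\to l\in\calC'$. By Lemma \ref{lemcomp}(b), $\Omega_l$
is supported by a measure $k$. By Lemma \ref{lemflux} and \eqref{eqarc},
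$k\in\calC$. So the image is also closed in $\calC'$, and $\Phi$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain} for $\alpha\ge\abar_\Omega(A)$]
Put $a=\Lambda_\Omega(\alpha,A)$ and $b=\alpha-a\ge0$. Then $\Omega$ is admissible,
hence supported. By Proposition \ref{propuniq}, two ground states of $\Omega$
differ by a translation which preserves $\Omega$. So they are equal, which proves
(a).

By Proposition \ref{prophodo}, $u$ has a single critical point, a nondegenerate
maximum. Hence $\Gamma$ is a single Jordan curve. It is real analytic because
$\nabla u\ne0$ on it; see [CGK] and [CGIKO, Theorem 8]. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thBM}]
The domain $\Omega=(1-s)\Omega_0+s\Omega_1$ is admissible, since
$\mu_\Omega\le(1-s)\mu_{\Omega_0}+s\mu_{\Omega_1}$ by [BL]. Let $k$ support $\Omega$.
Apply \eqref{eqsupp} to $\Omega_0$ and to $\Omega_1$, and take the convex
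combination. The integrals cancel, and the inequality follows. If equality
holds, then $k$ supports both $\Omega_0$ and $\Omega_1$, and Proposition
\ref{propuniq} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thMink}]
By Proposition \ref{propall} and Lemma \ref{lemflux}, the flux of an admissible
domain is balanced and supports that domain. So the map is injective by
Proposition \ref{propuniq}. It is onto by Lemmas \ref{lemcomp}(a) and
\ref{lemflux}.
\end{proof}

\subsection{Below the threshold}\label{subbelow}

\begin{proof}[End of proof of Theorem \ref{thmain}]
Call the given domain $\Omega_0$, and let $a_0=\abar_{\Omega_0}(A)$. Let $u_0$ and
$k_0$ be its ground state and flux for $(a,b)=(a_0,0)$. Since $\Lambda_{\Omega_0}$
is continuous, it suffices to treat all $(a,b)$ near $(a_0,0)$. The definition of
$m$ makes sense for $b<0$. Lemmas \ref{lemm} and \ref{lemcomp} remain true, with
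the same proofs, when $(a,b)$ varies along with the domains and the measures.

\emph{Step 1.} Let $k$ be balanced, and let $(a,b,k)$ be close to $(a_0,0,k_0)$,
where measures carry the weak topology. By Lemma \ref{lemcomp}(a), any domain
supported by $k$ is close to $\Omega_0$ after a translation. Its ground states
are close to $u_0$, uniformly and in $C^1_{\rm loc}$. Indeed, by (F1) the
$L^2$-normalized eigenfunctions are precompact in these topologies. Every limit
is optimal for $\Omega_0$, so it is a multiple of $u_0$. The levels $t$ converge
because the areas do.

It follows that $q>0$ on $\Gamma$, which is Lemma \ref{lemreg}. Given this,
Lemma \ref{lemupper}, Section \ref{secsupp} and Lemma \ref{lemW} do not use the
sign of $b$.

\emph{Step 2.} We show that Proposition \ref{propuniq} holds for $(a,b,k)$ in an
open neighborhood $\calN$ of $(a_0,0,k_0)$. Let $b<0$. The constants below are
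uniform near $(a_0,0,k_0)$, where $H$ and $P_*$ are bounded above and below by
positive constants.

The total variation of $k_P-R-k$ is $O(\sqrt P)$. So $W=H+\Pi W+O(\sqrt P)$ by
\eqref{eqMW}. Convexity in $P$ gives $W\le H$. Since $\Pi W$ is odd in $\nu$, it
follows that $W=H+O(\sqrt P)$. Hence there is a fixed $\kappa^*>\kappa_0$ such that
$Z_{\kappa^*}-g_{\kappa^*}\ge1$.

We slide only over $\kappa_0<\kappa\le\kappa^*$, and we replace $g_\kappa$ by
$$g_\kappa(P)=c_\kappa\big(\sqrt P-\sqrt{p_0}\big),\qquad p_0=\kappa^*|b|.$$
Here $c_\kappa$ is chosen so that $g_\kappa(P_2)=P_2\delta_\kappa(P_2)$, as before.
Then $0<c_\kappa\le C(\kappa-1)$. So for small $|b|$ we have $Z_{\kappa^*}>0$ and
$Z_\kappa(0,\cdot)=(\kappa-1)H-c_\kappa\sqrt{p_0}>0$. The values at $P=P_2$ are
unchanged, and still $g_\kappa''<0$. The proof of Proposition \ref{propuniq}
therefore goes through once we have the following substitutes for Lemma
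\ref{lem1d}:
\begin{enumerate}
\item[(i)] $P\delta_\kappa(P)/(\sqrt P-\sqrt{p_0})$ has negative derivative for
$P>p_0$;
\item[(ii)] $r(P/\kappa,\sigma-Pg_\kappa'')\ge r(P,\sigma)+d$ for $0<P\le P_2$, where
$d=g_\kappa(P)/P$.
\end{enumerate}

For (i), write $P\delta_\kappa(P)=\int_{1/\kappa}^1\beta(yP)y^{-2}dy$. By
\eqref{eqbeta}, for $1/\kappa\le y\le1$,
$$\partial_P\log\beta(yP)<\frac1{2P-|b|/y}\le\frac1{2P-2\sqrt{Pp_0}}
=\partial_P\log\big(\sqrt P-\sqrt{p_0}\big).$$

If $P\le p_0$, then $d\le0$, and (ii) follows from the monotonicity of $r$, whose
proof did not use $b\ge0$. Let $P>p_0$. Then $0<d\le\delta_\kappa(P)$ by (i). Since
$b<0$, inequality \eqref{eqG} now holds for $u\le1$ too. So on $[P/\kappa,P]$ we
have \eqref{eqdiff} with $\frac14$ replaced by $\lambda=\frac14(1-p_0/2P)^{-2}$. As
before, this gives $r(P/\kappa,\sigma+\lambda d)\ge r(P,\sigma)+d$. Finally,
$$\lambda d\le\frac d4\big(1-\sqrt{p_0/P}\big)^{-1}=-Pg_\kappa''(P),$$
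which proves (ii).

\emph{Step 3.} By Lemmas \ref{lemcomp}(b) and \ref{lemflux} there is $\eps>0$ with
the following property. Suppose that $|a-a_0|<\eps$, $|b|<\eps$, and that some
translate of $\Omega$ is at distance less than $\eps$ from $\Omega_0$. Then
$\Omega$ is admissible, and $(a,b,k)\in\calN$ for every $k$ which supports
$\Omega$.

Fix a set of normals. The triples $(a,b,l)$ such that $a$, $b$ and $\Omega_l$
satisfy these three conditions form an open convex set. The map
$(a,b,k)\mapsto(a,b,\Phi(k))$ is defined, continuous and injective on
$\calN\cap(\R^2\times\calC)$. As in Proposition \ref{propall}, its image meets the
convex set in a relatively open and closed subset. This subset contains all the
triples with $b=0$, so it is everything.

Thus every polygon near $\Omega_0$ is supported. By Lemma \ref{lemcomp}(b),
$\Omega_0$ is supported by some $k$, and $(a,b,k)\in\calN$. Assertions (a) and (b)
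follow as in the case $b\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corPH}]
Solutions exist by [CCo] and [CGIKO]. Part (a) follows from \eqref{eqdict} and
Theorem \ref{thmain}. For $\rho_-\ge0$, \eqref{eqdict} gives
$0\le\Lambda_\Omega(\alpha,A)-\alpha\le(\rho_-/\rho_+)\,\abar_\Omega(A)$. So
$\alpha>\alpha_0$ if $\rho_-/\rho_+$ is small, which proves (b). Part (c) is a
consequence of uniqueness.
\end{proof}

\section{Some open problems}\label{secopen}

Our method has a definite limit. If $b<0$, then not all admissible domains are
supported, as the following result shows.

\begin{prop}\label{propsharp}
If $-a<b<0$, the inequality of Theorem \ref{thBM} fails for some pair of
rectangles.
\end{prop}

\begin{proof}
Let $\Omega_w=(0,L)\times(0,w)$ and $w_0=\pi/\sqrt{|b|}$. For $w_0/2\le w<w_0$ put
$\gamma^2=\pi^2/w^2+b$. Split $v\in H^1_0(\Omega_w)$ as
$g(x_1)\sin(\pi x_2/w)+v^\perp$, where $v^\perp$ contains the higher modes in
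$x_2$. With constants independent of $L$ and $w$,
$$I:=\int(|\nabla v|^2+bv^2)\ge c\int(g'^2+\gamma^2g^2)+c\|v^\perp\|_{H^1}^2
\ge c'\gamma\|g\|_\infty^2+c'\|v^\perp\|_{L^4}^2.$$
Hence $\int_Ev^2\le C(|E|/\gamma+|E|^{1/2})\,I$. This gives
$m(\Omega_{w_0-\eps})\ge c\sqrt\eps$.

Fix $w_1<w_0$ with $\pi^2/w_1^2<a$. For large $L$ we have $m(\Omega_{w_1})\le C$
and $m(\Omega_{w_0+\eps})=0$. The inequality of Theorem \ref{thBM} would give
$m(\Omega_{w_0-\eps})\le C\eps$, which is false for small $\eps$.
\end{proof}

\begin{prob}(Low contrast)
Is the optimal configuration in a convex plane domain unique for
$\alpha\le\alpha_0$ as well?
\end{prob}

Proposition \ref{propsharp} does not exclude that the sublevel sets of $m$ are
convex under Minkowski addition when $b<0$. That would be a natural substitute
for Theorem \ref{thBM}.

\begin{prob}(Convexity)
In the situation of Theorem \ref{thmain}, is $\Omega\setminus D$ convex?
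\end{prob}

In the coordinates of Proposition \ref{prophodo}, this asks whether $\Gamma$ meets
each line $\theta=\text{const}$ only once.

\section*{Appendix: Standard facts}

\noindent{\bf(F1)} Let $\Omega$ be bounded and convex, $u\in H^1_0(\Omega)$, $u\ge0$
and $\Delta u\in L^\infty$. Then $u\in H^2(\Omega)$ [Gr, Theorem 3.2.1.2].
Comparison with functions of one variable shows that
$|\nabla u|\le C\operatorname{diam}\Omega\,\|\Delta u\|_\infty$. The trace of
$\nabla u$ is $-qn$ with $q\ge0$. In the interior, $u$ is locally in $W^{2,p}$ for
all $p<\infty$, and $\nabla u$ has modulus of continuity $Cr\log(1/r)$. See [GT,
Chapters 3 and 9].

\medskip
\noindent{\bf(F2)} Suppose that a domain in $\R^3$ is, near a boundary point, the
region above a Lipschitz graph in the direction $e$. Then a positive harmonic
function which vanishes on the graph has positive derivative in the direction $e$
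near that point [Ca]; see also [CS, Chapter 11]. We apply this to
$u(x)\cos(\sqrt b\,z)$ on $\Omega\times\R$ near $z=0$. If $b<0$ we use
$u(x)\cosh(\sqrt{|b|}\,z)$.

\medskip
\noindent{\bf(F3)} A nonconstant quasiregular map in the plane is a homeomorphism
followed by a holomorphic function (Sto\"\i low factorization). Locally
quasiconformal homeomorphisms satisfy the change of variables formula. See [AIM].

\medskip
\noindent{\bf(F4)} Let $k$ be a signed measure on $S^1$ with $\int\nu\,dk=0$. Then
$h''+h=k$ has exactly one solution with $\Pi h=0$. It is continuous, and
$\|h\|_\infty\le C|k|(S^1)$. If $k$ is balanced, then $h$ is the support function
of a convex body with nonempty interior whose Steiner point is the origin. The
Steiner point is an interior point, so $h>0$. See [Sc].

\section*{References}
{\footnotesize
\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

[AIM] Astala, K., Iwaniec, T., Martin, G., {\it Elliptic Partial Differential
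Equations and Quasiconformal Mappings in the Plane}, Princeton Univ. Press, 2009.

[BCDT] Bartolucci, D., Cosentino, P., Dutta, R., Thizy, P.-D., Uniqueness of
positive solutions of the planar Lane--Emden equation on bounded convex domains,
arXiv:2612.01713.

[BL] Brascamp, H.J., Lieb, E.H., On extensions of the Brunn--Minkowski and
Pr\'ekopa--Leindler theorems, including inequalities for log concave functions,
and with an application to the diffusion equation, J. Funct. Anal. 22 (1976),
366--389.

[CCh] Cabr\'e, X., Chanillo, S., Stable solutions of semilinear elliptic problems
in convex domains, Selecta Math. 4 (1998), 1--10.

[Ca] Caffarelli, L.A., A Harnack inequality approach to the regularity of free
boundaries, Part I, Rev. Mat. Iberoamericana 3 (1987), 139--162.

[CS] Caffarelli, L.A., Salsa, S., {\it A Geometric Approach to Free Boundary
Problems}, Amer. Math. Soc., 2005.

[CCo] Cantrell, R.S., Cosner, C., Diffusive logistic equations with indefinite
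weights: population models in disrupted environments, Proc. Roy. Soc. Edinburgh
112A (1989), 293--318.

[CWW] Cao, D., Wang, G., Wang, Y., Boundary regularity, finiteness and stability
of energy-maximizing vortex patches, arXiv:2611.19694.

[CGIKO] Chanillo, S., Grieser, D., Imai, M., Kurata, K., Ohnishi, I., Symmetry
breaking and other phenomena in the optimization of eigenvalues for composite
membranes, Comm. Math. Phys. 214 (2000), 315--337.

[CGK] Chanillo, S., Grieser, D., Kurata, K., The free boundary problem in the
optimization of composite membranes, Contemp. Math. 268 (2000), 61--81.

[CK] Chanillo, S., Kenig, C.E., Weak uniqueness and partial regularity for the
composite membrane problem, J. Eur. Math. Soc. 10 (2008), 705--737.

[CKT] Chanillo, S., Kenig, C.E., To, T., Regularity of the minimizers in the
composite membrane problem in $\R^2$, J. Funct. Anal. 255 (2008), 2299--2320.

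[CLPZZ] Chen, H.-G., Luo, P., Peng, S., Zhong, F., Zhou, Y., Uniqueness of
positive solutions of the Lane--Emden equation in smooth convex planar domains,
arXiv:2611.39692.

[CF] Colesanti, A., Fimiani, M., The Minkowski problem for torsional rigidity,
Indiana Univ. Math. J. 59 (2010), 1013--1039.

[Fa] Farina, A., One-dimensional symmetry for solutions of quasilinear equations
in $\R^2$, Boll. Unione Mat. Ital. 6-B (2003), 685--692.

[FMP] Ferreri, L., Mazari-Fouquer, I., Prunier, R., Unstable free boundary
problems in optimal control theory: existence and regularity, arXiv:2605.00694.

[FV] Ferreri, L., Verzini, G., Asymptotic properties of an optimal principal
Dirichlet eigenvalue arising in population dynamics, J. Funct. Anal. 287 (2024).

[GT] Gilbarg, D., Trudinger, N.S., {\it Elliptic Partial Differential Equations
of Second Order}, Springer, 1983.

[Gr] Grisvard, P., {\it Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.

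[J] Jerison, D., The direct method in the calculus of variations for convex
bodies, Adv. Math. 122 (1996), 262--279.

[Kr] Krein, M.G., On certain problems on the maximum and minimum of
characteristic values and on the Lyapunov zones of stability, Amer. Math. Soc.
Transl. (2) 1 (1955), 163--187.

[LLNP] Lamboley, J., Laurain, A., Nadin, G., Privat, Y., Properties of optimizers
of the principal eigenvalue with indefinite weight and Robin conditions, Calc.
Var. Partial Differential Equations 55 (2016), Art. 144.

[Li] Lin, C.-S., Uniqueness of least energy solutions to a semilinear elliptic
equation in $\R^2$, Manuscripta Math. 84 (1994), 13--19.

[MW] Monneau, R., Weiss, G.S., An unstable elliptic free boundary problem arising
in solid combustion, Duke Math. J. 136 (2007), 321--341.

[Sc] Schneider, R., {\it Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed.,
Cambridge Univ. Press, 2014.

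}

\end{document}
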